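\documentclass[11pt]{amsart}

\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsfonts,enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Sq}{Sq}
\DeclareMathOperator{\Div}{div}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\CP}{\mathbf{C}\mathrm{P}}
\newcommand{\pRc}{\mathcal{R}^{\mathrm{pRc}}}
\newcommand{\psc}{\mathcal{R}^{\mathrm{psc}}}
\newcommand{\MpRc}{\mathcal{M}^{\mathrm{pRc}}}
\newcommand{\Lk}{\mathcal{L}}
\newcommand{\Oh}{\mathcal{O}}

\title{Positive Ricci curvature on simply connected 7-manifolds}
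\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every closed simply connected $7$-manifold with torsion-free second homology carries a metric of positive Ricci curvature, and even a core metric. For spin manifolds of this kind it follows that the metrics of positive Ricci curvature fall into infinitely many path components. The main step is a way of closing loops in gluing constructions for positive Ricci curvature, which are usually confined to trees.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main Results}

For a closed smooth manifold $M$, let $\psc(M)$ and $\pRc(M)$ be the spaces of metrics of positive scalar curvature (psc) and of positive Ricci curvature (pRc). If $M$ is simply connected of dimension $7$, then $\psc(M)$ is nonempty \cite{GL}. If $M$ is also spin, an argument going back to Carr \cite{Carr} shows that $\psc(M)$ has infinitely many path components. Wraith \cite{WrModuli} proved the same for $\pRc(S^{4k-1})$, $k\ge2$. Burdick \cite{Bur} extended this to all spin manifolds of these dimensions that have a \emph{core metric}, which is a pRc metric on the complement of an open ball with round, strictly convex boundary. Core metrics originate in Perelman's construction of pRc connected sums \cite{Per}.

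Burdick's theorem reduces a question about $\pRc(M)$ to a question of existence, and existence is the harder problem. Whether a simply connected psc manifold must admit a pRc metric is a long-standing question; see \cite{ReSurgery} for a discussion of dimensions $5$, $6$ and $7$. In dimension $7$, Crowley and Wraith \cite{CW} answered it for $2$-connected manifolds. For $b_2>0$ the literature treats particular families. These include bundles and their connected sums \cite{Bur,ReBundles}, manifolds with large torus actions \cite{CG}, and certain manifolds with the cohomology ring of $\CP^2\times S^3$ or $S^2\times S^5$ \cite{Wang,ReCircle}. Our main result is the following.

\begin{mainthm}\label{A}
Every closed simply connected smooth $7$-manifold $M$ with $H_2(M;\Z)$ torsion-free admits a core metric, and hence a pRc metric.
\end{mainthm}

\noindent The manifold need not be spin. No condition is placed on its Betti numbers, cup and Massey products, linking form, Pontryagin class or smooth structure. The geometric hypothesis in Burdick's theorem can therefore be dropped for all of these manifolds.

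\begin{mainthm}\label{B}
If $M$ is as in Theorem \ref{A} and is spin, then $\pRc(M)$ has infinitely many path components. If in addition $p_1(M)=0$, so does the moduli space $\MpRc(M)=\pRc(M)/\mathrm{Diff}(M)$.
\end{mainthm}

The assumption on $H_2$ enters only through bordism. Call a closed simply connected $7$-manifold $M$ \emph{fillable} if it bounds a compact simply connected manifold $W$ such that $H_2(M)\to H_2(W)$ is an isomorphism. This is automatic when $H_2(M)$ is torsion-free, and what we prove is the following.

\begin{mainthm}\label{C}
Every fillable $7$-manifold admits a core metric.
\end{mainthm}

\noindent Every finitely generated abelian group is the second homology of a fillable manifold. However, not all simply connected $7$-manifolds are fillable. For instance $S^2\times SU(3)/SO(3)$ is not, because $xw_2w_3\neq0$ for the class $x$ pulled back from $S^2$. We do not settle the existence problem for manifolds that are not fillable.

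The known plumbing constructions of pRc metrics \cite{WrExotic,CW,ReSurgery} insert each building block at a much smaller scale than the one before it, so the blocks must be arranged along a tree. A tree is enough for $2$-connected manifolds \cite{CW}. To produce arbitrary cup products we take sums of spheres lying on different branches, and this creates loops. Our main contribution is Theorem \ref{Loop}, which closes such a loop while surgering away the circle it adds to the fundamental group. It holds in every dimension $n\ge6$.

\subsection{Outline}

Section \ref{TopSection} is topological. In Section \ref{KreckSection} we recall what we need from Kreck's surgery theory. In Section \ref{LinkSection} we show that every fillable manifold can be reached from $S^7$ by six elementary moves on collections of embedded spheres.

In Section \ref{RicSection} we carry out these moves with pRc. Sections \ref{ConeSection} and \ref{SYSection} put known gluing and surgery techniques in the form we need. Section \ref{NewSection} introduces a deformation along a circle action, states Theorem \ref{Loop}, and deduces Theorems \ref{A}, \ref{B} and \ref{C} from it. Theorem \ref{Loop} is proved in Section \ref{LoopSection}. Section \ref{Apps} contains further applications.

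\section{The Topological Story}\label{TopSection}

\subsection{The work of Kreck}\label{KreckSection}

Let $M^7$ be closed and simply connected. Put $\pi=H_2(M)$, and regard $w_2(M)$ as a homomorphism $w:\pi\to\Z/2$. Let $B=B(\pi,w)$ be the homotopy pullback of
$$BSO\xrightarrow{\ w_2\ }K(\Z/2,2)\xleftarrow{\ w\ }K(\pi,2).$$
This is the normal $2$-type of $M$ \cite{Kreck}. It has $\pi_1(B)=\pi_3(B)=0$ and $\pi_2(B)=\pi$, and $M$ has a normal $B$-structure inducing the identity on $H_2$. A filling of $M$ has such a structure as well. Conversely, by surgery below the middle dimension \cite[Section 3]{Kreck}, any compact $8$-dimensional $B$-manifold can be modified in its interior so that its map to $B$ is $4$-connected. Thus $M$ is fillable if it is zero in the bordism group $\Omega_7(B)$. The next two lemmas are standard.

\begin{lemma}\label{Free}
If $H_2(M)$ is torsion-free, then $M$ is fillable.
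\end{lemma}

\begin{proof}
We show that $\Omega_7(B)=0$ for $\pi=\Z^r$. If $w\ne0$, choose a basis of $\pi$ on which $w$ is nonzero exactly once. Then $\Omega_7(B)=\Omega_7^{\mathrm{Spin}^c}((\CP^\infty)^{r-1})$. This group vanishes because $\Omega_q^{\mathrm{Spin}^c}=0$ for odd $q\le7$ \cite{Stong}.

If $w=0$, then $\Omega_7(B)=\Omega_7^{\mathrm{Spin}}((\CP^\infty)^r)$. The only term of total degree $7$ in the Atiyah--Hirzebruch spectral sequence is $E^2_{6,1}=H_6((\CP^\infty)^r;\Z/2)$. The differentials $d_2$ into and out of it are dual to $\Sq^2$, the first after reduction mod $2$ \cite{Tei}. Here $\Sq^2$ is the derivation of $\Z/2[x_1,\dots,x_r]$ with $\Sq^2x_i=x_i^2$. By the K\"unneth formula it has no homology in positive degrees, so $E^3_{6,1}=0$.
\end{proof}

\begin{lemma}\label{Middle}
Let $M$ and $N$ be fillable, and suppose that some isomorphism $H_2(M)\cong H_2(N)$ preserves $w_2$. Then $M$ is obtained from $N$ by surgery on disjoint framed $3$-spheres.
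\end{lemma}

\begin{proof}
The union of the two fillings is a $B$-bordism $W$ between $N$ and $M$. Make $W\to B$ $4$-connected. Then $\pi_1(W)=\pi_3(W)=0$, and both boundary inclusions are isomorphisms on $\pi_2$. Hence $(W,N)$ and $(W,M)$ are $3$-connected. By duality $H_*(W,N)$ is free and concentrated in degree $4$. By Smale's theorem on minimal handle decompositions \cite{Smale}, $W$ is built on $N$ from $4$-handles.
\end{proof}

\subsection{Systems of spheres}\label{LinkSection}

A \emph{system} is a pair $(N,\Lk)$, considered up to diffeomorphism, where $N$ is a closed simply connected $7$-manifold and $\Lk$ is a finite collection of disjoint embedded $2$-spheres and $3$-spheres. A \emph{band sum} of two oriented members of $\Lk$ of the same dimension $a$ joins them by a tube along an arc, compatibly with the orientations. It is unique up to isotopy, because $N\setminus\Lk$ and the Grassmannian of oriented $a$-planes in $\R^6$ are simply connected. We consider the following moves.
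\begin{enumerate}[(M1)]
\item Delete a sphere from $\Lk$, or perform surgery on it with any framing.
\item Take the connected sum with either linear $S^5$-bundle over $S^2$, and add a section to $\Lk$.
\item Add a Hopf link of two $3$-spheres, contained in a ball disjoint from $\Lk$.
\item Replace a $2$-sphere by two disjoint sections of its tubular neighborhood.
\item Replace a $2$-sphere $T$ by a $3$-sphere in its tubular neighborhood that generates $\pi_3(T)$.
\item Replace two spheres of the same dimension by their band sum, for any choice of orientations.
\end{enumerate}
For a class of systems to be closed under (M4) or (M5), we only require it to contain the result of some choice of the new spheres.

\begin{prop}\label{Generate}
A class of systems that contains $(S^7,\emptyset)$ and is closed under (M1)--(M6) contains $(M,\emptyset)$ for every fillable $M$.
\end{prop}

\begin{proof}
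Choose a surjection $\Z^r\to\pi=H_2(M)$ with $r\ge1$. Let $W_0$ be the boundary connected sum of $r$ linear $D^6$-bundles over $S^2$, chosen so that $w_2(W_0)$ is the composite $\Z^r\to\pi\to\Z/2$. By (M2) the class contains $\partial W_0$ with sections $T_1,\dots,T_r$. Using (M4) and (M6) we can add a $2$-sphere in any homology class while keeping the $T_i$.

Do this for a basis of the kernel of $\Z^r\to\pi$. These spheres have trivial normal bundles, and we perform surgery on them. The result $N$ bounds the manifold $W_1$ obtained by attaching the corresponding $3$-handles to $W_0$. We have $H_2(W_1)=\pi$ and $H_3(W_1)=0$, and $N\to W_1$ is $4$-connected. So $N$ is fillable and $H_3(N)=0$. By Lemma \ref{Middle}, $M$ is obtained by surgery on a collection $\mathcal K$ of framed $3$-spheres in $N$.

By Whitehead's exact sequence $\Gamma(\pi_2N)\to\pi_3(N)\to H_3(N)$ \cite{Wh}, the group $\pi_3(N)$ is generated by composites of the Hopf map with elements of $\pi_2(N)$. The $T_i$ generate $\pi_2(N)$. Thus (M4), (M5) and (M6) produce a collection $\mathcal K'$ of $3$-spheres that is homotopic to $\mathcal K$, sphere by sphere. We then delete the $T_i$.

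A generic homotopy between embeddings of a $3$-manifold in a $7$-manifold is an isotopy except for finitely many crossings. A crossing replaces one sphere by its band sum with a suitably oriented meridian of a sphere $T$, which may be the same sphere. To obtain a meridian of $T$, add a Hopf link by (M3) and take the band sum of one of its components with $T$. So (M3) and (M6) carry $\mathcal K'$ to $\mathcal K$, and (M1) finishes the proof.
\end{proof}

\section{The pRc Story}\label{RicSection}

An \emph{isotopy} of metrics is a path of pRc metrics, and $\Ric>\Lambda$ means $\Ric>\Lambda g$ for a constant $\Lambda\ge0$. We write $ds_k^2$ for the unit round metric on $S^k$.

The constructions below involve auxiliary choices of cutoff functions and of small or large constants. Each choice need only be sufficiently fine in terms of the earlier ones, uniformly over compact families of data. The constructions can therefore be performed continuously along a path of data, and the isotopy class of the result is constant along such a path. They also preserve any compact group of symmetries of the data. We use both facts throughout.

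\subsection{The work of Perelman, Colding and Naber}\label{ConeSection}

If $h$ is a metric on $L^{d-1}$, the Ricci tensor of $dt^2+f(t)^2h$ has no mixed terms, and
\begin{equation}\label{Warp}
\Ric(\partial_t,\partial_t)=-(d-1)\frac{f''}{f},\qquad \Ric|_{TL}=\Ric_h-\bigl((d-2)f'^2+ff''\bigr)h.
\end{equation}
So the metric has pRc whenever $f''<0$, $|f'|\le1$ and $\Ric_h>d-2$.

\begin{definition}
A compact $d$-dimensional space is \emph{conic} if it is a Riemannian manifold away from finitely many \emph{cone points}, near each of which the metric is
$$dr^2+\kappa^{-2}\sin^2(\kappa r)\,h$$
for some $\kappa>0$. Here the \emph{link} $(L,h)$ is closed and connected, with $\Ric_h>d-2$.

A \emph{piece} is a connected conic pRc manifold with one boundary component, which has a collar $dt^2+f(t)^2h$ with $t$ increasing outward, $0<f'\le1$, $f''<0$ and $\Ric_h>d-2$. We call $h$ the \emph{boundary metric}. A piece without cone points is \emph{smooth}.
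\end{definition}

\noindent When we describe the topology of a conic manifold, we delete open neighborhoods of the cone points, so that the links become boundary components.

The first lemma goes back to Gao and Yau \cite{GY}, and for pRc to Wraith \cite{WrDeform}.

\begin{lemma}\label{Jet}
Let $g_0$ and $g_1$ satisfy $\Ric>\Lambda$ and have the same $1$-jet along a compact submanifold $Z$. Let $r$ be the distance to $Z$, and let $\chi$ be a cutoff function equal to $1$ near $Z$. If $\chi$ is supported close enough to $Z$ and $r|\nabla\chi|+r^2|\nabla^2\chi|$ is small enough, then $g_0+\tau\chi(g_1-g_0)$ has $\Ric>\Lambda$ for all $\tau\in[0,1]$.
\end{lemma}

\begin{proof}
Since $g_1-g_0=O(r^2)$, the $2$-jet of the new metric is everywhere close to a convex combination of the $2$-jets of $g_0$ and $g_1$. For a fixed $1$-jet, the Ricci tensor is an affine function of the second derivatives.
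\end{proof}

Suitable cutoffs are given by slowly varying functions of $\log r$. We note two consequences. First, a totally geodesic two-sided hypersurface with pRc induced metric $h$ can be given a collar $dt^2+\cos^2(t)h$. Hence a conic pRc manifold with such a boundary becomes a piece once we trim part of the collar and rescale $h$.

Second, near any smooth point we can arrange constant curvature $\kappa^2$, provided $(d-1)\kappa^2>\Lambda$. Multiply $\sin(\kappa r)$ by a function that is $C^2$-close to $1$, equal to $1$ outside a small ball, and equal to a constant $c<1$ near $r=0$. This turns the point into a cone point with round link and preserves $\Ric>\Lambda$. We call this \emph{marking} the point.

The next lemma is a version of \cite[Lemma 2.1]{CN}, and plays the role of Perelman's neck \cite{Per}.

\begin{lemma}\label{Neck}
Consider a cone point of a conic manifold with $\Ric>\Lambda$. Let $h_\tau$, $\tau\in[0,1]$, be a path of metrics of equal volume with $\Ric>d-2$, starting at the link. The metric can be changed in an arbitrarily small neighborhood of the point, preserving $\Ric>\Lambda$, so that the link becomes $c^2h_1$ with $c$ arbitrarily close to $1$.
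\end{lemma}

\begin{proof}
By Moser's theorem we may assume that the volume form of $h_\tau$ is independent of $\tau$. For large $T$, let $\tau(r)$ pass from $1$ to $0$ on $J=[e^{-2T},e^{-T}]$, with $r|\tau'|+r^2|\tau''|=O(1/T)$. Choose $q(r)$ supported in $[e^{-2T-1},e^{-T+1}]$ with $0\le q\le T^{-3/2}r^{-2}$, the upper bound being attained on $J$. Solve
$$\rho''=-(\kappa^2+q)\rho,\qquad\rho(0)=0,$$
and normalize $\rho$ so that it equals $\kappa^{-1}\sin\kappa(r+r_0)$ beyond the support of $q$. As $T\to\infty$ we have $\int rq\,dr\to0$. Hence $r_0\to0$, and $\rho'\to1$ uniformly on $[0,e^{-T+1}]$.

The new metric is $dr^2+\rho^2h_{\tau(r)}$. The shape operator of its slices is $\rho'/\rho+A$, where $A=\frac12\tau'h_\tau^{-1}\partial_\tau h_\tau$ is trace-free. Therefore
$$\Ric(\partial_r,\partial_r)=(d-1)(\kappa^2+q)-|A|^2,\qquad |A|^2=O(T^{-2}r^{-2}).$$
In an orthonormal frame, the mixed terms are given by $\Div A=O(T^{-1}r^{-2})$. The tangential terms differ from those in \eqref{Warp} by $O(T^{-1}r^{-2})$, so they are at least $\delta r^{-2}$ for a fixed $\delta>0$. The errors are supported on $J$, where $q$ is much larger than $T^{-2}r^{-2}$. Since $(d-1)\kappa^2>\Lambda$, we get $\Ric>\Lambda$.
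\end{proof}

\begin{corollary}\label{Glue}
Let $P$ be a piece and let $\gamma$ be an isotopy from a metric $h_0$ to its boundary metric. There is $v(P,\gamma)>0$ with the following property. Suppose that a cone point of a conic manifold with $\Ric>\Lambda$ has link $h$ with $\vol(h)<v(P,\gamma)$. Suppose also that $h$ is joined to a multiple of $h_0$ through metrics with $\Ric>d-2$ and volume at least $\vol(h)$. Then an arbitrarily small neighborhood of the point can be replaced by $P$, preserving $\Ric>\Lambda$.
\end{corollary}

\begin{proof}
Follow the given path by $\gamma$, and rescale every metric to have volume $\vol(h)$. If this volume is small, the whole path has $\Ric>d-2$. By Lemma \ref{Neck} we can make the link $\lambda^2$ times the boundary metric of $P$, with $\lambda$ less than the slope $f'$ at $\partial P$. Cut the cone at a small radius and attach a rescaled copy of $P$. The two warping functions meet in a concave corner, and by \eqref{Warp} smoothing the corner preserves $\Ric>\Lambda$.
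\end{proof}

\subsection{The work of Sha and Yang}\label{SYSection}

On unit horizontal and vertical vectors, the Ricci curvatures of $g_B+\varphi^2ds_k^2$ are
\begin{equation}\label{Fiber}
\Ric_B-k\frac{\Hess\varphi}{\varphi}\qquad\text{and}\qquad(k-1)\frac{1-|\nabla\varphi|^2}{\varphi^2}-\frac{\Delta\varphi}{\varphi}.
\end{equation}
The Ricci eigenvalues of $dr^2+f(r)^2ds_k^2+h(r)^2ds_l^2$ are
\begin{equation}\label{Double}
-k\frac{f''}{f}-l\frac{h''}{h},\qquad
-\frac{f''}{f}+(k-1)\frac{1-f'^2}{f^2}-l\frac{f'h'}{fh},\qquad
-\frac{h''}{h}+(l-1)\frac{1-h'^2}{h^2}-k\frac{f'h'}{fh}.
\end{equation}
In the next two statements $k,l\ge2$, $D$ is a fixed small ball in the unit sphere $S^{l+1}$, and $S^k_\varepsilon$ is round of radius $\varepsilon$.

\begin{theorem}[{\cite[Lemma 1]{SY}}]\label{SY}
For all small $\varepsilon$ there is a pRc metric $dr^2+f^2ds_k^2+h^2ds_l^2$ on $D^{k+1}\times S^l$, with $f$ concave, that agrees near the boundary with $S^k_\varepsilon\times D$.
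\end{theorem}

\noindent The concavity of $f$ is part of the construction; see also the proof of \cite[Lemma 3.19]{Bur} and \cite[Section 3]{ReSurgery}. We also need a variant that stops halfway through the surgery. Its proof uses a small power of $r$ as a warping function, as in \cite{HNW}.

\begin{lemma}\label{Pinch}
For all small $\varepsilon$ there is a doubly warped conic pRc metric on the cone over $S^k\times S^l$ that agrees near the boundary with $S^k_\varepsilon\times D$. Its link is a product of round spheres.
\end{lemma}

\begin{proof}
We look for a metric $dr^2+\varepsilon^2f^2ds_k^2+h^2ds_l^2$. Mark the center of $D$, so that $h=c_0\sin r$ on $(0,2r_1]$ with $c_0<1$. Choose $\alpha\in(0,\frac12)$ with $2k\alpha<(l-1)(c_0^{-2}-1)$, and choose $c_1<c_0$ with $c_1^{-2}>2k+1$.

Replace $h$ by $c(r)\sin r$, where $c(r)$ increases from $c_1$ to $c_0$ on a compact interval $J\subset(0,r_1)$ and $r|c'|+r^2|c''|<\delta$. Let $f$ be a concave smoothing of $\min\{A\sin r,(r/r_1)^\alpha,1\}$, where $A$ is so large that the first corner lies to the left of $J$.

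The first expression in \eqref{Double} is positive off $J$. On $J$ it is at least $(k\alpha(1-\alpha)-O(\delta))r^{-2}$. For $r\le2r_1$ the third is at least
$$r^{-2}\bigl((l-1)(c(r)^{-2}-1)-krf'/f-O(\delta)\bigr).$$
We have $rf'/f\le1$ everywhere, and $rf'/f\le2\alpha$ wherever $c(r)\ne c_1$. So both expressions are positive for small $\delta$, and they do not involve $\varepsilon$. The second is $(k-1)(\varepsilon f)^{-2}-O(r^{-2})$, which is positive for small $\varepsilon$ because $f\le Ar$. The link is $\varepsilon^2A^2ds_k^2+c_1^2ds_l^2$, and it has $\Ric>k+l-1$.
\end{proof}

We refer to Lemma \ref{Pinch} as \emph{pinching} the fiber $S^k$ over the center of $D$.

Spheres contain regions to which these results apply. Let $u$ be the height function of the unit hemisphere $S^m_+$. Let $\psi$ be concave, with $\psi(u)=u$ near $0$ and $\psi(u)=\varepsilon$ for $u\ge2\varepsilon$. The \emph{flattened sphere} $S^m_+\times_\psi S^k$ is $S^{m+k}$ with the metric $g_{S^m_+}+\psi(u)^2ds_k^2$. Since $\psi(u)$ is a concave function on $S^m_+$, formula \eqref{Fiber} shows that this metric has pRc for $m,k\ge2$. Linear interpolation from $\psi$ to the identity is an isotopy to the round metric. If $y$ is a linear coordinate on $S^m_+$ orthogonal to $u$, then $\{y=0\}$ is a totally geodesic flattened sphere. So for $m\ge3$ the ball $\{y\ge0\}$ gives a piece, and we can pinch a fiber in its interior.

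\subsection{The new work}\label{NewSection}

Corollary \ref{Glue} needs a link of small volume. We produce such links from a circle action.

\begin{definition}
A conic manifold is \emph{polar} if it has an isometric $O(2)$-action that preserves the warped structure near the cone points and the boundary, and whose smooth part is locally equivariantly diffeomorphic to $\R^{d-2}\times\R^2$ with the linear action on $\R^2$.
\end{definition}

\noindent Away from the fixed set, a polar metric is locally $g_V+w^2d\theta^2$, where $V$ is the orbit space and $w$ is the length of the Killing field. Given an invariant smooth function $v>0$ and constants $\eta\in(0,1)$ and $s\ge0$, we define the \emph{thinned} metric
$$g_s=g_V+\varphi^2d\theta^2,\qquad \varphi=w\,(1+sw^2/v^2)^{-\eta/2}.$$
It is smooth across the fixed set, because $(\varphi^2-w^2)/w^4$ is smooth. For $\eta=1$ and constant $v$ this would be Cheeger's deformation \cite{Chee}. Taking $\eta$ small is what allows $v$ to vary.

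We will also twist the orbits. Let $\xi$ be a principal circle bundle over $V$. Regluing invariant open subsets of $X$ by the transition functions of $\xi$, acting through $SO(2)$, gives a manifold $X_\xi$. Choose a connection whose local connection forms $A$ are smooth $O(2)$-invariant forms on $X$. Then $g_{s,\xi}=g_V+\varphi^2(d\theta+A)^2$ is a smooth metric on $X_\xi$.

\begin{lemma}\label{Thin}
Suppose that $\Ric>\Lambda$ on a compact subset $K$ of the smooth part of $X$. If $\eta$ is small enough, then $g_s$ has $\Ric>\Lambda$ on $K$ for every $s\ge0$, and $g_{s,\xi}$ does for all large $s$.
\end{lemma}

\begin{proof}
Write $\varphi=\Phi(w,v)=v\,\zeta(w/v)$, where $\zeta(x)=x(1+sx^2)^{-\eta/2}$. We have
$$\zeta''(x)=-\eta sx\,(1+sx^2)^{-\eta/2-2}\bigl(3+(1-\eta)sx^2\bigr)\le0.$$
So $\Phi$ is concave and homogeneous of degree one. Moreover $w\Phi_w/\Phi=1-\beta$ and $v\Phi_v/\Phi=\beta$, where $\beta=\eta sw^2/(v^2+sw^2)\in[0,\eta)$. Taking Hessians on $V$ gives
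$$-\frac{\Hess\varphi}{\varphi}\ \ge\ -\frac{\Hess w}{w}+\beta\left(\frac{\Hess w}{w}-\frac{\Hess v}{v}\right).$$
The tensor $\Hess w/w$ is a component of the curvature of $g$, so the bracket is bounded on $K$. By \eqref{Fiber} with $k=1$, the lower bound for the Ricci curvature drops by at most $C\eta$, with $C$ independent of $s$. This proves the first claim, with a margin that is uniform in $s$.

Let $F=dA$. Twisting changes the horizontal and vertical Ricci curvatures by $O(\varphi^2|F|^2)$, and introduces the mixed term $\pm\frac12\bigl(\varphi\Div_VF+3F(\nabla\varphi,\cdot)\bigr)$. By $O(2)$-invariance, $F$ annihilates the normal vectors of the fixed set, so $F(\nabla w,\cdot)=O(w)$. Since $\Phi_w\le\varphi/w$ and $\Phi_v\le\varphi/v$, all of the changes are $O(\varphi)$. Finally, $\varphi\to0$ uniformly on $K$ as $s\to\infty$.
\end{proof}

Thinning respects warped products:
\begin{equation}\label{Compat}
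\text{if }g=dt^2+f(t)^2h\text{ and }v=f(t)\,v_0,\text{ then }g_s=dt^2+f(t)^2h_s,
\end{equation}
where $h_s$ is thinned using the function $v_0$ on the slice. The same holds for twisting if the connection is pulled back from the slice. Unless we say otherwise, $v$ is equal to the warping function near the cone points and the boundary, and the connection is pulled back there. Apply Lemma \ref{Thin} to the links and the boundary with $\Lambda=d-2$, and then to the remaining compact set. Together with \eqref{Warp}, this shows that $g_s$ is conic with $\Ric>\Lambda$ for all $s$, and that it is a piece if $g$ is. The same is true of $g_{s,\xi}$ for large $s$.

\begin{prop}\label{Flexible}
Let $X$ be a polar piece and let $\xi$ be a circle bundle over its orbit space. Then $X_\xi$ is a piece. The isotopy class of each link, and of the boundary, depends only on the restriction of $\xi$ and on the corresponding equivariant isotopy class for $X$.

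Without changing these classes, the links can be made arbitrarily small multiples of any given metrics in them. In particular, pieces whose boundary metrics lie in these classes can be glued in at any of the cone points. If $\xi$ is trivial and all the data are equivariant, the result is polar.
\end{prop}

\begin{proof}
The first part follows by thinning in families, since the choices of $v$ and of the connection form convex sets. Fix $s_0$ so that $g_{s,\xi}$ is a piece for all $s\ge s_0$. The volume of each link decreases to $0$ as $s\to\infty$. For large $s$, follow the link from parameter $s$ back to $s_0$, and then along a fixed isotopy to the given metric. After rescaling to constant volume this path has $\Ric>d-2$, so Lemma \ref{Neck} and Corollary \ref{Glue} apply.
\end{proof}

Our links will be sphere bundles. Let $E\to S^a$ be a vector bundle of rank at least $3$, with $a\ge2$. Connection metrics on $S(E)$ with round base and sufficiently small round fibers have pRc \cite[9.70]{Besse}. They form a single isotopy class, which we call \emph{standard}. If $E=E'\oplus\R^2$ with $O(2)$ acting on $\R^2$, they likewise define an equivariant class. The standard class bounds the smooth piece $D(E)$, which is half of $S(E\oplus\R)$. For any trivialization $S(E)\cong S^a\times S^b$ it contains the product metric, so it also bounds the smooth piece $D^{a+1}\times S^b$.

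Twisting the standard class of $S(E'\oplus\R^2)\to S^2$ by a bundle $\xi$ pulled back from $S^2$ gives the standard class of $S(E'\oplus\xi)$. To see this, split $E'$ into plane bundles and a trivial bundle, use connections of constant curvature, and take $v$ constant. Then $g_{s,\xi}$ is a connection metric, for a Yang--Mills connection, whose fiber is a thinned round sphere. Shrinking the fibers preserves pRc \cite[9.70]{Besse}, and once they are small enough we can undo their thinning.

We can now state the theorem that closes loops. Let $L=S^a\times S^b$ with $a\ge2$ and $b\ge3$, and let $O(2)$ act linearly on $S^b$ with fixed set $S^{b-2}$.

\begin{theorem}\label{Loop}
Let $X$ be an oriented polar piece whose fixed set is connected. Suppose that the links of two cone points are equivariantly identified with $L$, inducing opposite orientations, and lie in the equivariant isotopy class of the product metric. Let $X^*$ be obtained by gluing these two links together and then performing surgery on a suitable circle in the fixed set that crosses $L$ once. Then $X^*$ is a polar piece. Its boundary and its other links lie in the same equivariant isotopy classes as before.
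\end{theorem}

\noindent Here we allow one of the identifications with $L$ to be composed with the central element $-1\in O(2)$. This makes no difference below. We postpone the proof and first deduce the main theorems.

\begin{definition}\label{Model}
A \emph{model} for a system $(N,\Lk)$ consists of a $7$-dimensional polar piece $X$ with connected fixed set, a circle bundle $\xi$ over its orbit space, and a division of the cone points into \emph{active} and \emph{passive} ones, subject to the following conditions.
\begin{enumerate}
\item The boundary of $X$ is equivariantly isotopic to the round $S^6$.
\item Each active link is equivariantly isotopic to a product $S^a\times S^{6-a}$, with $a\in\{2,3\}$ and $O(2)$ acting on the second factor.
\item Each passive link of $X_\xi$ is isotopic to the boundary of a specified smooth piece, which need not have any symmetry.
\item Filling the passive links of $X_\xi$ with these pieces gives the complement in $N$ of an open ball and of a tubular neighborhood of $\Lk$. The boundary $S^6$ is that of the ball, and the active links of $X_\xi$ are the normal sphere bundles of the members of $\Lk$, as linear sphere bundles.
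\end{enumerate}
\end{definition}

The twisting and the passive fillings are performed only at the very end. Until then the $O(2)$-action remains available.

\begin{lemma}\label{Moves}
The class of systems that have a model contains $(S^7,\emptyset)$ and is closed under (M1)--(M6).
\end{lemma}

\begin{proof}
A round cap is a model for $(S^7,\emptyset)$. We write $b=6-a$. All gluings of polar pieces below are equivariant and use Proposition \ref{Flexible}. Each piece we glue in has connected fixed set meeting its boundary, so the fixed set stays connected.

(M1) Declare the cone point passive, and assign to it the piece $D(E)$ or $D^{a+1}\times S^b$ described above.

(M2) Pinch one fiber in the half $\{y\ge0\}$ of the flattened sphere $S^{a+1}_+\times_\psi S^b$, with $O(2)$ acting on $S^b$. The resulting polar piece $P_a$ is the complement of an unknotted $S^b$ in a ball. Equivalently, it is the complement of a ball and of a neighborhood of $S^a\times\{\mathrm{pt}\}$ in $S^a\times S^{b+1}$. Mark a fixed point of $X$ and glue in $P_2$ there. Extend $\xi$ over $P_2$ with degree $0$ or $1$ on $S^2$, according to which $S^5$-bundle is wanted.

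(M4) Pinch the fibers $S^a$ over two fixed points in the product $S^a_\varepsilon\times S^{b+1}_+$. Glue this piece in at the given active point, and extend $\xi$ by pulling it back from $S^a$. This also works for $a=3$.

(M3) Glue in $P_3$ and apply the previous step twice. We get a summand $S^3\times S^4$ containing three spheres $S^3\times\{x_i\}$. Perform surgery on one of them, with the framing given by quaternion multiplication. This change of framing extends over the complementary $S^3\times D^4$, so the summand becomes $S^7$. The other two spheres become $S^3\times\{0\}$ and $\{(q,qx):q\in S^3\}$ for some $x\neq0$. These are two fibers of the Hopf map $S^7\to S^4$, so they form a Hopf link.

(M6) Let $Q_a$ be the product $S^{a+1}_+\times S^b_\varepsilon$ with two fibers $S^b$ pinched. Topologically it is $\Pi\times S^b$, where $\Pi$ is $S^{a+1}$ minus three balls. Let $T_1$ and $T_2$ be the spheres to be summed. Glue in $Q_a$ at the cone point of $T_1$. Then apply Theorem \ref{Loop} to one cone point of $Q_a$ and the cone point of $T_2$. The other cone point of $Q_a$ is active. By composing the identifications with reflections of $S^a$ and $S^b$, we can realize any orientations of the $T_i$ while meeting the orientation hypothesis.

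Extend $\xi$ over $Q_a$ by a bundle on $\Pi$ with the required degrees on the two glued boundary components. It extends further over the surgery, because it is trivial near the circle.

To identify the result, remove balls centered on $T_1$ and $T_2$ and glue the two boundary pairs $(S^6,S^{a-1})$ together. This gives a sphere $T'\subset N\#(S^1\times S^6)$. It is a band sum of $T_1$ and $T_2$, pushed off the balls, along a band over the new handle. The connected sum of the two tubular neighborhoods, minus a neighborhood of $T'$, is a linear $S^b$-bundle over $(S^a\times I)\,\natural\,(S^a\times I)=\Pi$. An oriented bundle over $\Pi$ is determined by its restriction to two boundary spheres, so this bundle is the twisted $Q_a$. Thus, before the surgery on the circle, our manifold is the complement of $T'$ and of the other spheres. The circle generates the fundamental group, so the surgery cancels the handle. It returns $N$, with $T'$ the band sum of $T_1$ and $T_2$.

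(M5) Let $\Oh(j)$ be the plane bundle of Euler number $j$ over $S^2$. We first change the way the action sits on the link of $T$. The piece $Q_2$ is polar for a second copy of $O(2)$, acting on a plane in $\R^5$ orthogonal to the first. Twist $Q_2$ along this second action by a bundle on $\Pi$ that has degree $0$ on the outer boundary and degrees $\pm1$ on the links. All choices can be made invariant under the first action. We obtain a polar piece whose boundary is the standard $S^2\times S^4$, and whose two links are the standard $S(\Oh(1)\oplus\R\oplus\R^2)$.

Glue this piece in at the cone point of $T$, and extend $\xi$ by a bundle on $\Pi$ with degree $1$ on the second link. After twisting, that link is the sphere bundle of $\Oh(1)\oplus\R\oplus\Oh(1)$, which is trivial. Declare it passive, with filling $D^3\times S^4$. What we have added is then a linear $S^4$-bundle over $S^2\times I$. So the topology is unchanged, but the link of $T$ in $X$ is now $S(\Oh(1)\oplus\R\oplus\R^2)$.

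Next let $\sigma_1,\sigma_2,\sigma_3$ be the usual orthonormal coframe of the unit $S^3$, with $\sigma_3$ dual to the Hopf field. With $\psi$ as in Section \ref{SYSection}, consider
$$g_{S^4_+}+t^2(\sigma_1^2+\sigma_2^2)+\psi(u)^2\sigma_3^2,\qquad t\ge\max\psi.$$
This is a smooth metric on $S(\Oh(1)\oplus\R^4)$. Its Ricci tensor is block diagonal, with blocks
$$3-\frac{\Hess\psi}{\psi},\qquad \frac4{t^2}-\frac{2\psi^2}{t^4},\qquad-\frac{\Delta\psi}{\psi}+\frac{2\psi^2}{t^4},$$
all of which are positive. Let $O(2)$ act on two coordinates of $S^4_+$ orthogonal to $u$ and $y$. The half $\{y\ge0\}$ is the disk bundle $D(\Oh(1)\oplus\R\oplus\R^2)$. Its boundary is totally geodesic and has a metric of the same form, with $S^3_+$ in place of $S^4_+$. This boundary metric is standard: first make $t$ large, and then deform $\psi$ linearly to the identity.

Now take $t=\varepsilon$. Over $\{u>2\varepsilon\}$ the metric is a product with $S^3_\varepsilon$, so we can pinch this fiber over a fixed point with $y>0$. The pinched sphere projects to $S^2$ by the Hopf map, and its link is as in Definition \ref{Model}(2). Glue this piece in at the link of $T$, and extend $\xi$ by pulling it back from $S^2$.
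\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
By Proposition \ref{Generate} and Lemma \ref{Moves}, the system $(M,\emptyset)$ has a model. Twist it and fill its passive points, using Proposition \ref{Flexible}. This gives a smooth pRc metric on the complement of a ball in $M$, with strictly convex boundary that is isotopic to the round sphere. By \cite[Theorem C]{BurProd}, restated as \cite[Theorem 3.12]{Bur}, a pRc metric with convex boundary can be changed to have strictly convex boundary isometric to any metric in the same isotopy class. Hence $M$ has a core metric.
\end{proof}

\begin{proof}[Proof of Theorems \ref{A} and \ref{B}]
Lemma \ref{Free} and Theorem \ref{C} give a core metric, and a manifold with a core metric has a pRc metric \cite[Corollary 3.18]{Bur}. This proves Theorem \ref{A}. By \cite[Theorem B]{Bur}, $\pRc(M)$ has infinitely many path components for any spin manifold of dimension $4k-1\ge7$ with a core metric. By \cite[Theorem D]{Bur}, so does $\MpRc(M)$ if moreover $H^1(M;\Z/2)$ and the Pontryagin classes vanish. This proves Theorem \ref{B}.
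\end{proof}

\subsection{Closing a loop}\label{LoopSection}

Let $L_0$ be $L$ minus an invariant open ball around a fixed point. The idea behind Theorem \ref{Loop} is to carry a tiny copy of $L_0$ along a geodesic from one cone point to the other. Each of the two links then becomes the double of $L_0$, which we fill with $L_0\times I$. We begin by describing the new links.

Fix a smooth polar piece $C$ of dimension $d=a+b$ whose boundary is a linear sphere. Fix also an equivariant isotopy $\gamma$ from the round metric to its boundary metric. Let $h$ be a polar conic metric on $L$ with $\Ric>\Lambda$ and with a single cone point, whose link is round. The link $\ell_s$ of the thinned metric $h_s$ has volume decreasing to $0$. For large $s$ we can therefore glue in $C$ by Corollary \ref{Glue}, using the path from $\ell_s$ back to $\ell_0$. The result is a smooth polar metric on $L_0\cup C$ with $\Ric>\Lambda$.

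We write $[h\#C]$ for its equivariant isotopy class. It is independent of $v$, $\eta$ and $s$, and it is constant along paths of metrics $h$. If $\vol(\ell_0)<v(C,\gamma)$, it can be computed with $s=0$. For a smooth metric $h$ we define $[h\#C]$ by first marking a fixed point. The class then depends only on the equivariant isotopy class of $h$, and on the path component of the marked point together with the frame used to attach $C$.

\begin{lemma}\label{Cap}
There is a choice of $C\cong L_0$ and $\gamma$ such that, for the product metric $h$, the class $[h\#C]$ contains the boundary metric of a smooth polar piece $L_0\times I$.
\end{lemma}

\begin{proof}
\emph{Step 1: the choice of $C$.} Start with the flattened sphere $S^{a+1}_+\times_\psi S^{b-1}$, with $O(2)$ acting on $S^{b-1}$. Apply Theorem \ref{SY} over a small ball around the point $u=1$. The result is a pRc metric
$$dr^2+f^2ds_{b-1}^2+k^2ds_a^2$$
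on $L$, where $f$ is concave and vanishes at both ends, and $k>0$.

This metric is equivariantly isotopic to the product. Indeed, after moving $f$ slightly toward a sine function, $dr^2+f^2ds_{b-1}^2$ has positive curvature. By \eqref{Double}, replacing $k$ by $\delta k$ with $\delta\le1$ preserves pRc. Now replace $\delta k$ by $\delta((1-\tau)k+\tau)$ for $\tau\in[0,1]$. This multiplies $k'/k$ and $k''/k$ by a common factor in $[0,1]$. So the first two expressions in \eqref{Double} are convex combinations of their positive values at $\tau=0$ and $\tau=1$. The third is positive if $\delta$ is small. At $\tau=1$ we interpolate $f$ linearly to the sine function.

Next slide the ball, within the product region $\{u>2\varepsilon\}$, into $\{y>0\}$. Call the resulting metric $h'$. The totally geodesic sphere $\{y=0\}$ divides $(L,h')$ into $\bar C=\{y\ge0\}\cong L_0$ and a half $\bar D$ of the flattened sphere. By Lemma \ref{Jet} we may assume that near this sphere the metric is $dt^2+\rho(t)^2m$, where $\rho$ is a multiple of $\cos t$ and $\Ric_m>d-2$. Trimming $\bar C$ and $\bar D$ gives pieces $C$ and $D$ with boundary metric $m$. Let $\gamma$ be the isotopy from the round metric to $m$ given by flattening, and let $\bar\gamma$ be its reverse.

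\emph{Step 2: $[h'\#C]$ contains the double of $\bar C$.} Extend $\bar C$ past its boundary by $dt^2+\rho^2m$, with $\rho$ strictly concave, until it ends in a cone point with link $\lambda^2m$. We can take $\lambda$ as small as we like. Given a polar piece $P$ and an equivariant isotopy $\beta$ from $m$ to its boundary metric, let $Z(P,\beta)$ be the result of gluing in $P$ by Corollary \ref{Glue}. A deformation of the pair $(P,\beta)$ gives a deformation of $Z(P,\beta)$.

For the constant path, $Z(D,\mathrm{const})$ is equivariantly isotopic to $h'$, and $Z(C,\mathrm{const})$ is equivariantly isotopic to the double of $\bar C$. In each case the two metrics differ only in the concave warping function of the neck and in the scale of the second half.

Deform $D$ to a round cap by undoing the flattening, so that its boundary metric follows $\bar\gamma$. Mark the center. Then continue through rotationally symmetric pieces to a piece $D'$ whose round link has volume less than $v(C,\gamma)$. This shows that $[h'\#C]=[Z(D',\bar\gamma)\#C]$, and the right side can be computed with $s=0$. It is therefore represented by $Z(C',\bar\gamma)$, where $C'$ is $D'$ with $C$ glued in.

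The piece $C'$ is just $C$ with a neck attached, along which the metric runs outward through $\bar\gamma$. Shorten this path and the path $\beta=\bar\gamma$ at the same time. This deforms $(C',\bar\gamma)$ to $(C,\mathrm{const})$ and proves the claim.

\emph{Step 3: the double bounds.} Let $t$ be the distance to $\partial\bar C$. Let $\omega$ be a concave function of $t$ that equals $t$ near $0$, has positive derivative on a short interval $[0,t_0)$, and is constant on the rest of $\bar C$. The level sets of $t$ are convex, so $\Hess\omega\le0$. Moreover $-\Delta\omega/\omega>0$ on $\{t<t_0\}$, with limit $d-1$ at $t=0$.

Add to $\omega$ a small multiple of an invariant function that vanishes near $\partial\bar C$ and has negative Laplacian outside $\{t<t_0/2\}$. Such a function is obtained by cutting off a solution of $\Delta z=-1$. By \eqref{Fiber}, the metric $h'+\omega^2d\vartheta^2$ on $\bar C\times S^1$, with the circles over $\partial\bar C$ collapsed, now has pRc. The half $0\le\vartheta\le\pi$ is diffeomorphic to $L_0\times I$, and it is polar for the original action. Its boundary is totally geodesic and is the double of $\bar C$.
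\end{proof}

\begin{proof}[Proof of Theorem \ref{Loop}]
Let $n=a+b+1$, and call the two cone points $p_1$ and $p_2$. By Proposition \ref{Flexible} we may assume that in every link each component of the fixed set has diameter less than $\pi$. Take a shortest path $\sigma:[0,l]\to X$ from $p_1$ to $p_2$ in the metric completion of the fixed set. It cannot pass through the tip of a cone whose link has diameter less than $\pi$, and it cannot touch the strictly convex boundary. The fixed set is totally geodesic, so $\sigma$ is an embedded geodesic of $X$. It is radial near its ends, where it determines fixed points $q_1$ and $q_2$ in the two links.

We first make the metric a warped product near $\sigma$. Choose $f$ on $[0,l]$ that agrees near the ends with the warping functions of the two cones and has $f''<0$ in the interior. Then $|f'|\le1$. Let $(U,g_U)$ be a small $(n-1)$-dimensional ball of constant curvature $4$, with the linear action. The metric
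\begin{equation}\label{Tube}
dt^2+f(t)^2g_U
\end{equation}
has pRc, and its axis is a geodesic. Identify a neighborhood of the axis with a neighborhood of $\sigma$, using Fermi coordinates for parallel frames adapted to the action. The two metrics then have the same $1$-jet along $\sigma$. Near $p_i$ the identification is $(t,x)\mapsto(t,\exp_{q_i}x)$, and both metrics are warped by $f$.

Interpolate between them with a cutoff that depends only on the distance from $x$ to the center of $U$. Apply Lemma \ref{Jet} in the two links with $\Lambda=n-2$, and along the remaining compact part of $\sigma$ with $\Lambda=0$. We obtain a polar piece that equals \eqref{Tube} near $\sigma$, after shrinking $U$.

Now mark the center of $U$, keeping $\Ric_{g_U}>n-2$, in the same way for all $t$. The metric is then singular along $\sigma$, and it has pRc elsewhere by \eqref{Warp}. The two links become conic metrics $h_1$ and $h_2$ with cone points $q_1$ and $q_2$.

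Next we thin. Let $v_0$ be the warping function of $U$ near its cone point, and extend it to invariant functions $v_i$ on the links that are positive away from $q_i$. Take $v=fv_0$ near $\sigma$ and $v=fv_i$ near $p_i$. Take $v$ as usual near the other cone points and the boundary, and let it be positive elsewhere. Choose $\eta$ so small that all the thinned links and the thinned boundary have $\Ric>n-2$, and so that Lemma \ref{Thin} applies to the compact complement of the warped regions. By \eqref{Warp} and \eqref{Compat}, the metric $g_s$ has pRc for all $s$. Near $\sigma$ it equals $dt^2+f^2(g_U)_s$.

For large $s$, glue $C$ into $(U,(g_U)_s)$ by Corollary \ref{Glue}, keeping $\Ric>n-2$. Use the same gluing for every $t$. By \eqref{Warp} the result has pRc, and the singularity along $\sigma$ has disappeared. We have obtained a polar piece in which a tube around $\sigma$ is replaced by $C\times I$, and whose links at $p_1$ and $p_2$ represent $[h_1\#C]$ and $[h_2\#C]$.

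The fixed set of $L$ is connected. By the orientation hypothesis, the frames at $q_1$ and $q_2$ define the same orientation of $L$. The adapted frames with a given orientation form two path components, which are interchanged by $-1\in O(2)$. So we may assume that the two frames lie in the same component. Both links are then the class of Lemma \ref{Cap}, up to one and the same equivariant isometry of $L$. By Proposition \ref{Flexible} we can fill each of them with the polar piece $L_0\times I$.

It remains to identify the manifold. The two fillings and the tube $C\times I$ are joined end to end, and together they form a single copy of $L_0\times I$. This copy is attached along its entire boundary to the complement of a neighborhood of $\sigma$. Now write
$$L_0\times I\cong(L_0\times I)\cup_{S^{n-2}\times I}(S^{n-2}\times D^2).$$
Attaching the first part identifies the two links away from the circle formed by $\sigma$. Attaching the second part performs surgery on that circle. So the manifold is $X^*$. The boundary and the other links have changed only by equivariant isotopies.
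\end{proof}

\section{Further Applications}\label{Apps}

\subsection{Connected sums}

Manifolds with core metrics are closed under connected sum. The connected sum of such a manifold with a lens space has a socket metric in the sense of \cite{Bur}, and hence a pRc metric \cite[Theorem 3.17 and Corollary 3.18]{Bur}. Since \cite[Theorem B]{Bur} holds for socket metrics, Theorem \ref{C} has the following consequence.

\begin{corollary}
Let $M^7$ be fillable and let $Y^7$ be a lens space or a sphere. Then $Y\#M$ admits a pRc metric. If $Y\#M$ is spin, then $\pRc(Y\#M)$ has infinitely many path components.
\end{corollary}

\subsection{Special holonomy and Stein boundaries}

A closed $7$-manifold with holonomy $G_2$ is spin and Ricci-flat. Many simply connected examples have torsion-free $H_2$, including examples with $b_2>0$ \cite{CHNP}. By Theorem \ref{B}, each of them also carries infinitely many isotopy classes of pRc metrics. In the $2$-connected case, the existence of a pRc metric follows from \cite{CW}.

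A Stein domain of complex dimension $4$ is built from handles of index at most $4$, so the inclusion of its boundary is $3$-connected. Theorem \ref{C} therefore applies with no condition on torsion.

\begin{corollary}
If a simply connected closed $7$-manifold bounds a handlebody with handles of index at most $4$, then it admits a core metric. In particular, this holds for every simply connected Stein fillable $7$-manifold.
\end{corollary}

\subsection{Rational homotopy types}

We end by observing that rational homotopy theory gives no obstruction to pRc on simply connected spin $7$-manifolds.

\begin{corollary}
Every closed simply connected spin $7$-manifold $M$ has the rational homotopy type of a manifold that admits a core metric.
\end{corollary}

\begin{proof}
Attach $3$-handles to $M\times I$ along $k$ spheres that generate the torsion of $H_2(M)$. This gives a bordism $W_1$ from $M$ to a manifold $M_1$ with torsion-free $H_2$. The map
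$$H_3(M_1)\cong H_3(W_1)\to H_3(W_1,M)=\Z^k$$
has finite cokernel, and $\pi_3(M_1)\to H_3(M_1)$ is onto. So we can attach $k$ further handles, of index $4$, along spheres whose images form a rational basis. The resulting simply connected bordism $W$ from $M$ to a manifold $M'$ has $H_*(W,M;\mathbf Q)=0$. By duality $H_*(W,M';\mathbf Q)=0$ as well, so $M$ and $M'$ are rationally homotopy equivalent. Since $H_2(M')=H_2(M_1)$, Theorem \ref{A} applies to $M'$.
\end{proof}

\end{document}
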